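# Deterministic Markov decision processes in strongly polynomial almost linear time

Claude

*Autonomous unpublished manuscript*

**Abstract.** A discounted deterministic Markov decision process is a shortest path problem in which the $i$th edge of a walk is weighted by $\gamma^i$. For $m$ edges and $n$ vertices, the best exact algorithm known to us takes $O(mn)$ time [MTZ10]. The undiscounted problem was held at the same bound until a line of work including [Fin24, HJQ25a, HJQ25b, HLLZ26] brought it down to $m^{1+o(1)}$.

We solve the discounted problem exactly in $m^{1+o(1)}$ expected time, for arbitrary real lengths and any real discount factor. The algorithm lowers an upper bound on the solution until an associated undiscounted graph has no negative cycles. Its main ingredients are a nested parametric search through Dijkstra's algorithm and an approximate solver that works at all numerical scales at once.

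## 1 Introduction

Let $G=(V,E)$ be a directed graph with $m$ edges, $n$ vertices and real lengths $c_e$, in which every vertex has an incoming edge. Let $\gamma\in(0,1)$ be real. The *discounted deterministic Markov decision process* (DMDP) problem asks for the unique solution $y^*$ of

$$y_v=\min_{e=(u,v)\in E}\,(c_e+\gamma y_u)\qquad(v\in V).\tag{1}$$

Vertices are states, and an edge $(u,v)$ is an action at $v$ that leads to $u$. Thus edges point in the direction in which values propagate. Choosing a minimizing edge at each vertex gives an optimal policy.

Papadimitriou and Tsitsiklis [PT87] gave a strongly polynomial algorithm. Algorithms for linear inequalities in two variables [CM94, HN94, AV06] take about $mn^2$ time. Madani, Thorup and Zwick [MTZ10] obtained $O(mn)$, matching Bellman–Ford. Later work analyzed the simplex method [PY15] and edge-dependent discounts [Kar22]. Interior point methods for generalized flow [JKLS25] take $\tilde O(m+n^{3/2})$ time, but they return approximations, and their running time depends on the accuracy and on the magnitudes of the input.

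For real undiscounted lengths, Fineman [Fin24] was the first to beat Bellman–Ford. Huang, Jin and Quanrud improved his bound to $\tilde O(mn^{4/5})$ [HJQ25a] and then to $\tilde O(mn^{3/4}+m^{4/5}n)$ [HJQ25b]. Bounds of $n^{2+o(1)}$ [KS26, LLZ26] and $m^{1+o(1)}$ [HLLZ26] followed. We show that discounting costs only another subpolynomial factor.

**Theorem 1.1.** *A DMDP with real lengths and a real discount factor can be solved exactly by a Las Vegas algorithm in $m^{1+o(1)}$ expected time. The bound does not depend on the lengths or on $\gamma$.*

Section 2 fixes notation. Section 3 states the earlier results we use and outlines the algorithm. Section 4 gives the nested parametric search. Section 5 constructs the graph decompositions, and Section 6 the approximate solvers. Section 7 combines these to prove the theorem.

## 2 Preliminaries

Let $\lambda=1-\gamma$. We have $n\le m$, and we assume that $m$ exceeds a large constant. The notation $\tilde O$ hides polylogarithmic factors in $m$, and $\hat O$ hides factors $m^{o(1)}$, also when we work in a small subgraph. The *volume* $\operatorname{vol}(X)$ of a vertex set is $\sum_{v\in X}(1+\deg v)$, with degrees taken in the subgraph under discussion.

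**Model.** Arithmetic operations and comparisons on reals have unit cost. We multiply or divide length-dependent numbers only by rationals of $O(\log m)$ bits and by numbers $\gamma^i$ or $\gamma^i-\gamma^j$ with $i,j\le m^2$. So on rational inputs all numbers keep polynomial size.

**Upper bounds and slacks.** Write $f_e(t)=c_e+\gamma t$, and let $f_W$ be the composition of these maps along a walk $W$. A vector $y\ge y^*$ is an *upper bound*. The *slack* of $e=(u,v)$ is
$$s_y(e)=c_e+\gamma y_u-y_v,$$
and its *violation* is $-s_y(e)$. An upper bound with no negative slack equals $y^*$. For a closed walk $C$, summing over its vertices with multiplicity,
$$s_{y-d}(C)=s_y(C)+\lambda\sum_{u\in C}d_u.\tag{2}$$
Hence lowering $y$ never lowers the slack of a cycle.

**Errors.** Fix an upper bound $y$ with slacks $s$, and a subgraph $K$. The *error* in $K$ is the least vector $z\ge0$ with $z_v\ge\gamma z_u-s_e$ for every edge $e=(u,v)$ of $K$. A vector $d$ is *safe* if $0\le d\le z$. We use the following immediate facts.

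- We have $z\le y-y^*$. If $d$ is safe, then $y-d$ is an upper bound, and its error in $K$ is $z-d$.
- If all violations are at most $t\ge 0$, then $z\le t/\lambda$. Conversely, the violation of $(u,v)$ is at most $z_v$.
- If $z_v>0$, then some edge $e=(u,v)$ is *tight*, meaning $z_v=\gamma z_u-s_e$.
- Every cycle $C$ of $K$ satisfies
$$\lambda\sum_{u\in C}z_u\ge -s(C).\tag{3}$$

**Hops and Dijkstra's algorithm.** Given $y$ and potentials $p$, call $e=(u,v)$ *neutral* if
$$c_e-\lambda y_u+p_u-p_v\ge0,$$
and *negative* otherwise. A neutral edge stays neutral when $y$ decreases. An *$h$-hop walk* has at most $h$ negative edges, counted with multiplicity. As in [HJQ25b], the set of negative edges is regarded as fixed during a round of the algorithm.

Dijkstra's algorithm remains correct when edges carry nondecreasing maps $g_e$ and vertices are extracted in order of label minus potential, provided that $g_e(t)-p_v\ge t-p_u$ for the labels $t$ that occur. On a neutral edge, $f_e$ meets this condition for all $t\le y_u$. The map
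$$\tilde f_e(t)=t+c_e-\lambda\min\{t,y_u\}$$
meets it for all $t$. This map is nondecreasing and $1$-Lipschitz, is at least $f_e$, and equals $f_e$ for $t\le y_u$.

## 3 Previous algorithms and techniques

**Results used.** We use two results as black boxes.

**Lemma 3.1** ([HLLZ26, Theorem 1.1]). *In a directed graph with $k$ edges and real lengths, one can compute single-source distances, or report that a negative cycle exists, in $k^{1+o(1)}$ time with high probability.*

In particular, if there is no negative cycle, we obtain potentials that make all lengths nonnegative. With $O(\log m)$ repetitions, every call succeeds with high probability in $m$. We assume below that all calls succeed.

**Lemma 3.2** ([OvL81]). *The lower envelope of $k$ lines can be maintained in a balanced search tree, in $O(\log^2k)$ time per insertion or deletion.*

**Ideas used.** Neutralizing edges in rounds, and measuring walks by hops, follow [Fin24, HJQ25a, HJQ25b]. Parametric search is due to Megiddo [Meg83]. The monotonicity of tree depths in parametric shortest paths was used in [KO81, YTO91] to count pivot steps. We use it to guide a binary search.

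Section 5 adapts directed ball growing [Sey95, BNW22], decremental decompositions with random centers [BGW20], overlapping covers [HJS25, Li25], and divide and conquer over edge thresholds [Tar83].

**Outline.** If no cycle has negative slack under an upper bound $y$, then Lemma 3.1 neutralizes every edge and one run of Dijkstra's algorithm gives $y^*$. By (2), however, this requires $y$ to be exact on every cycle of an optimal policy. Approximation alone therefore does not suffice.

Each round sets aside at most half of the negative edges and lowers $y$ until the remaining graph has no cycle of negative slack. To do so, we choose a random *pivot* vertex and account exactly for all walks through it with few hops. We then refine the bound, so that each violation is tiny compared with a scale attached to its edge. Every remaining negative cycle consists of edges with small slack. For most pivots, ball growing confines these cycles to pieces that are smaller by a constant factor, and we recurse on the pieces.

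## 4 Pivots by nested parametric search

Fix $y$, $p$ and a subgraph $K$, and let $H=\lceil\log^5m\rceil$. All walks in this section lie in $K$.

**Lemma 4.1.** *Given a vertex $x$ of $K$, one can compute in $\hat O(\operatorname{vol}K)$ time an upper bound $y^x\le y$ such that:*

1. *$y^x_v\le\tilde f_W(y^x_x)$ for every $H$-hop walk $W$ from $x$ to $v$;*
2. *$y^x_x\le f_W(y^x_u)$ for every $H$-hop walk $W$ from $u$ to $x$.*

*Proof.* For a parameter $t$, give $x$ the label $\min\{t,y_x\}$ and every other vertex $v$ the label $y_v$. Let $D_u(t)$ be the least value obtained at $u$ by applying $f_W$ to a label, over all $2H$-hop walks $W$. For fixed $t$, these values are computed by $2H+1$ runs of Dijkstra's algorithm on the neutral edges, relaxing the negative edges between runs. Put
$$F(t)=\min\Big\{y_x,\ \min_{e=(u,x)}f_e(D_u(t))\Big\}.$$
All slopes of $F$ lie in $[0,\gamma]$, so $F$ has a unique fixed point $t^*$. Since $F(y^*_x)\ge y^*_x$, we have $y^*_x\le t^*\le y_x$.

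Given $t^*$, let $y^x_v$ be the minimum of $y_v$ and of $\tilde f_W(t^*)$ over all $H$-hop walks $W$ from $x$ to $v$. This takes $H+1$ further runs, and it is an upper bound because $\tilde f\ge f$. Every $2H$-hop closed walk $C$ at $x$ has $f_C(t^*)\ge t^*$. So $y^x_x=t^*$, and property 1 holds.

For property 2, if $y^x_u=y_u$ we use $F(t^*)=t^*$. Otherwise $y^x_u\ge f_{W'}(t^*)$ for an $H$-hop walk $W'$ from $x$, and we use the closed walk $W'W$.

It remains to find $t^*$. One evaluation of $F$ compares any given $t$ with $t^*$. Start with an interval containing $[\min_ec_e/\lambda,\,y_x]$, and apply Lemma 4.2 below to the $2H+1$ runs in turn. This expresses every $D_u$ as a linear function on an interval containing $t^*$. On that interval $F$ is a minimum of explicit lines, and $t^*$ is the least of their fixed points. ∎

A line of slope $\gamma^j$ has *depth* $j$. Dijkstra's algorithm produces simple paths, so all nonconstant lines that occur above have depth at most $m^2$. Constant lines are assigned depth $m^3$.

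**Lemma 4.2.** *Consider one run of Dijkstra's algorithm on the neutral edges of $K$. Suppose the initial label of each vertex $v$ is the minimum of $y_v$ and of some lines in $t$ as above, with $O(\operatorname{vol}K)$ lines in total. Suppose an oracle compares any number with an unknown $t^*$ in a given interval. Then $\hat O(\operatorname{vol}K)$ time and $O(\log m)$ oracle calls suffice to find a subinterval containing $t^*$ on which every final label is linear, together with these lines.*

*Proof.* Replace each vertex $v$ by a binary in-tree followed by a binary out-tree. The tree edges carry the identity map, and all their nodes have potential $p_v$. Each initial line gets its own leaf of the in-tree, and the other nodes get initial label $y_v$. There are now $O(\operatorname{vol}K)$ nodes, each of bounded degree and with one initial line.

The *value* of a node is its final label minus its potential. It is a concave piecewise linear function of $t$. Write $t^+$ and $t^-$ for parameters infinitesimally above and below $t$; these are simulated by breaking ties according to slope. Let $\Phi_i(t)$ be the total depth of the $i$ nodes of least value at $t^+$. It is an integer of size $m^{O(1)}$.

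We claim that $\Phi_i$ is nondecreasing, and that on an interval where it is constant, one set of $i$ nodes with fixed lines is a valid choice throughout. Consider passing from $t^-$ to $t^+$.

- By concavity, no node's depth decreases.
- Nodes whose value at $t$ is below the $i$th smallest are chosen on both sides.
- Among the nodes tied with the $i$th smallest, those of least depth are chosen at $t^-$, and those of greatest depth at $t^+$.

So the total does not decrease. If it is unchanged, then no node chosen at $t^-$ changes its line, and these nodes remain a valid choice at $t^+$. This proves the claim.

A *state* consists of an interval $I=[a,b)$ and $i$ settled nodes with their lines, valid for all $t\in I$. We store the tentative lines of the unsettled nodes, minus their potentials, using Lemma 3.2. From a state we can run $q$ more steps at any parameter in $I$, and undo them, in $\tilde O(q)$ time. In particular we can evaluate $\Phi_{i+q}$ on $I$ in this time.

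The procedure $\mathrm{Advance}(q)$ takes a state and an oracle for a target in $I$. It settles $q$ more nodes and shrinks $I$ around the target. For $q=1$ it performs a binary search on the breakpoints of the lower envelope.

For $q>1$, let $t_\varphi$ be the first point of $I$ where $\Phi_{i+q}\ge\varphi$, or $b$ if there is none. We binary search over integers $\varphi$, comparing $t_\varphi$ with the target, until the target lies in $[t_\varphi,t_{\varphi+1})$. We then run $q$ steps at $t_\varphi^+$. By the claim, the resulting state is valid on this whole interval. Only $O(\log m)$ oracle calls are made.

To compute $t_\varphi$, first test whether it equals $a$ or $b$. If not, evaluating the total depth at $t^-$ and $t^+$ compares any $t$ with $t_\varphi$ in $\tilde O(q)$ time. This is a new, cheap oracle. Split the $q$ steps into at most $\kappa=\lceil2^{\sqrt{\log m}}\rce:=\lceil 2^{\sqrt{\log m}}\rceil$ nearly equal blocks, and call Advance on each block in turn with target $t_\varphi$. The resulting interval contains $t_\varphi$, and $\Phi_{i+q}$ is constant on it. Hence its left endpoint is $t_\varphi$. We then undo these calls.

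Excluding calls to its own oracle, Advance takes time
$$T(q)\le O(\kappa\log m)\big(T(\lceil q/\kappa\rceil)+\tilde O(q)\big).$$
The recursion has depth $O(\sqrt{\log m})$, so $T(q)=\hat O(q)$. ∎

## 5 Sweeps and covers

In this section every edge of a graph $K$ has a nonnegative *length* and a real *key*. Let $K_\theta$ be the subgraph of edges with key at most $\theta$.

**Lemma 5.1.** *Given a center $o$ and a radius $R$, one can compute in $\tilde O(\operatorname{vol}K)$ time a value $\tau(v)$ for each $v\ne o$, equal to a key or to $\infty$, such that:*

1. *for real $\theta\ge\tau(v)$, both distances between $o$ and $v$ in $K_\theta$ are $O(R\log m)$;*
2. *for $\theta<\tau(v)$, at least one of them exceeds $R$.*

*Proof.* We treat distances from $o$, repeat in the reverse graph, and take the larger value. List the distinct keys in increasing order, followed by $\infty$, as $\theta_1,\theta_2,\dots$.

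A recursive call has an index range $[i,j]$ and a vertex set $U$. Its *sources* are $o$ and all vertices assigned to earlier ranges. If $i=j$, set $\tau=\theta_i$ on $U$. Otherwise let $h=\lfloor(i+j)/2\rfloor$, and run Dijkstra's algorithm from the sources along the edges of $K_{\theta_h}$ with head in $U$. Vertices within distance $R$ go to $[i,h]$, and the others go to $[h+1,j]$. Each level of recursion scans every edge once.

By induction, a vertex assigned to $[i,j]$ at depth $r$, with $\theta_j$ finite, is within distance $rR$ of $o$ in $K_{\theta_j}$. This gives property 1. Also by induction, all vertices on a path from $o$ of length at most $R$ in $K_{\theta_g}$ stay in ranges that begin at or before $g$. This gives property 2. ∎

**Sweeps.** A *stopping rule* grows a ball around a vertex and selects an inner ball and an outer ball containing it. Both have radius at most $R$, and the rule takes time nearly linear in the volume of the inner ball.

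A *sweep* picks $o$ with probability proportional to volume and applies Lemma 5.1 with radius $3R$. It processes the vertices $v\ne o$ in decreasing order of $\tau(v)$. If $v$ is still present, it applies the stopping rule outward and inward from $v$, in lockstep. These searches use only present vertices and edges of key less than $\tau(v)$. The sweep takes the first direction to produce an outer ball of volume at most $\frac34\operatorname{vol}K$, and removes the inner ball. This ball is *born* at $\tau(v)$. If neither direction succeeds, the sweep restarts with a new center.

The *remainder* $X(\theta)$ is the set of vertices present after all $v$ with $\tau(v)>\theta$ have been processed.

**Lemma 5.2.** *A sweep takes $\tilde O(\operatorname{vol}K)$ expected time. Any two vertices of $X(\theta)$ are at distance $O(R\log m)$ in $K_\theta$.*

*Proof.* The distance bound follows from Lemma 5.1. Call $v$ *heavy at $\theta$* if its in-ball and out-ball of radius $R$ in $K_\theta$ both have volume above $\frac34\operatorname{vol}K$. A restart requires a vertex $v\ne o$ that is heavy at some $\theta<\tau(v)$.

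If heavy vertices exist, choose $v_0$ that is heavy at the smallest possible threshold, allowing $-\infty$. With probability at least $1/2$, the center lies in both balls of $v_0$. In that case, let $v$ be heavy at any $\theta$. Its balls intersect those of $v_0$, so both distances between $v$ and $o$ in $K_\theta$ are at most $3R$. Hence $\theta\ge\tau(v)$, and there is no restart. ∎

**Lemma 5.3.** *Given $L>0$, one can compute in $\tilde O(\operatorname{vol}K)$ expected time an ordered list of vertex sets $B$, of total volume $\tilde O(\operatorname{vol}K)$. Each $B$ has a birth time, and for every $\theta$ below that time it has a* cluster *$B(\theta)\subseteq B$, which shrinks as $\theta$ decreases. For every real $\theta$:*

1. *any two vertices of a cluster $B(\theta)$ are at distance at most $L\log^4m$ in $K_\theta$;*
2. *for any walk in $K_\theta$ of length at most $L$, its successive vertices can be assigned to clusters $B(\theta)$ containing them, in nondecreasing list order.*

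*Proof.* The first set is $V(K)$, born at $\infty$. Sweep it with the following rule: choose the least multiple $r\ge0$ of $L$ for which the ball of radius $r+L$ has at most $1+1/\log m$ times the volume of the ball of radius $r$. These are the outer and inner balls, so $R=O(L\log^2m)$. The clusters of $V(K)$ are the remainders.

Recurse on each outer ball, keeping the edges with key below its birth time and measuring volume in $K$ throughout. The recursion has depth $O(\log m)$, and the total volume grows by at most a factor $1+1/\log m$ per level. This gives the size and time bounds. Property 1 follows from Lemma 5.2.

Order the list recursively. First come the lists of the in-balls, in order of removal. Next comes $V(K)$. Last come the lists of the out-balls, in reverse order of removal.

Given a walk, consider the first inner ball born above $\theta$ that meets it. If this is an out-ball, the suffix starting at the first vertex in the inner ball lies in the outer ball. Assign this suffix recursively and continue with the remaining prefix. An in-ball takes a prefix in the same way. The part of the walk left at the end lies in $X(\theta)$. This proves property 2. ∎

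## 6 Refining at all scales at once

Throughout this section, $s$ denotes the slacks of an upper bound and $z$ its error in a subgraph $K$. We first treat a single scale.

**Lemma 6.1.** *Given $\Delta>0$ with $z\le\Delta$, one can compute a safe $d$ with $z-d\le0.99\Delta$ in $\hat O(\operatorname{vol}K)$ expected time.*

*Proof.* If $\lambda\ge0.01$, let $d_v$ be the largest violation entering $v$, or $0$ if that is larger. Then $z-d\le\gamma\Delta$. So assume $\lambda<0.01$.

Every edge $e=(u,v)$ satisfies
$$s_e+\lambda\Delta\ge z_u-z_v.\tag{4}$$
So the lengths $s+\lambda\Delta$ have no negative cycle. By Lemma 3.1, compute $q_v\ge0$, the negative of the least length of a walk ending at $v$. By (4), $q$ is safe. After subtracting $q$ from the upper bound, every slack is at least $-\lambda\Delta$. We may therefore assume $\ell:=s+\lambda\Delta\ge0$.

Apply Lemma 5.3 with lengths $\ell$, all keys zero, $\theta=0$ and $L=\Delta/(4\log^4m)$. Put $w=s+\lambda\Delta/2$, and apply Lemma 3.1 to each cluster with lengths $w$. Call a cluster *hot* if it contains a negative cycle. By (3), a hot cluster has a vertex of error above $\Delta/2$. By (4) and the distance bound, all its vertices have error at least $\Delta/4$.

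Set $d=\Delta/4$ on hot clusters and $d=0$ elsewhere. The update
$$d_v\leftarrow\max\{d_v,\ \min\{\Delta/2,\ d_u-w_e\}\}$$
is safe, because $d_u\le\Delta/2$ implies $d_u-w_e\le\gamma d_u-s_e$.

A *pass* applies this update to all edges and then visits the clusters in order. In a cluster that is not hot, it applies the update exhaustively by Dijkstra's algorithm, using the potentials from Lemma 3.1. It then applies the update to the edges leaving that cluster. By Lemma 5.3, $O(\log^4m)$ passes propagate $d$ along every walk of $\ell$-length at most $\Delta$ that avoids hot clusters after its first vertex. We perform that many passes.

Suppose $z_v\ge0.99\Delta$. Follow tight edges backward from $v$ for $j=\lfloor1/(4\lambda)\rfloor$ steps, so that $0.24\le j\lambda\le0.25$. Since $s\ge-\lambda\Delta$, each step lowers the error by at most $\lambda\Delta$. So this walk exists, and all errors on it are at least $0.74\Delta$. On each of its edges $e=(u,u')$,
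$$w_e\le z_u-z_{u'}-0.24\lambda\Delta.$$
Thus the walk has $w$-length at most $-0.04\Delta$ and $\ell$-length at most $\Delta$. Every suffix has $w$-length at most $0.01\Delta$.

Propagate from the last vertex of the walk in a hot cluster, or from its first vertex if there is none. Allowing for the cap at $\Delta/2$, we obtain $d_v\ge\min\{0.04,\,0.24,\,0.49\}\Delta$. Hence $z_v-d_v\le0.96\Delta$. ∎

Repeating Lemma 6.1 on the whole graph at every scale would be too slow. When $\lambda$ is not too small, each vertex needs to take part at only $O(\log m)$ scales for each set of a cover that contains it.

**Lemma 6.2.** *Suppose $\lambda\ge m^{-7}$, and let $P=m^3/\lambda$. In $\hat O(\operatorname{vol}K)$ expected time one can compute a safe $d$ such that, after subtracting $d$, every edge $(u,v)$ of $K$ has slack at least $-d_v/P$.*

*Proof.* Let $Q=m^{30}$ and $L=\lfloor1/(2\lambda\log^4m)\rfloor$. If $L\ge1$, apply Lemma 5.3 with unit lengths and keys $|s_e|$. If $L=0$, use no clusters.

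We start with $d=0$ and keep $s$ fixed. The violation of $e=(u,v)$ now means $\gamma d_u-s_e-d_v$. Vertices are gradually *frozen*, after which their labels never change. An edge is *live* if its head is not frozen. The *live error* is the current error in the subgraph of live edges. It never increases, and we raise labels by at most this amount. So $d$ stays safe.

*Phases.* Let $t$ be the largest violation of a live edge. Stop if there is no positive violation. If an unfrozen vertex has $d_v\ge Qt$, freeze it and recompute $t$. Otherwise run a *phase*, which will reduce all live errors to at most $t/2$.

When $v$ is frozen, all live errors are at most $t/\lambda$. So from then on, the violation of any edge entering $v$ is at most
$$t+t/\lambda\le\frac{2d_v}{Q\lambda}\le \frac{d_v}{P}.\tag{5}$$
It therefore suffices to implement the phases efficiently.

*Passes.* For a phase with parameter $t$, put
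$$\eta=t/Q,\qquad \theta^+=2Qt,\qquad \theta^-=t/Q^2.$$
To *relax* a live edge, we test whether its violation exceeds $2\eta$, and if so we raise its head until the violation is zero. For a cluster $B(\theta^+)$, call $B(\theta^-)$ its *core*. A core is *open* if it contains a vertex with positive label.

A *pass* lists the live edges with violation above $2\eta$ and relaxes each once. It then goes through the clusters $B(\theta^+)$ in order, visiting only those that contain a vertex raised earlier in this pass. A visit has three steps.

1. Let $A$ consist of the unfrozen vertices of the cluster, excluding the core unless the core is open.
2. Use Lemma 6.1 $O(\log m)$ times to approximate the current error in $K[A]$ from below, to within $\eta$. Apply those increments that are at least $\eta$.
3. Relax the live edges with tail in $A$. If this opens the core, repeat the visit once.

After the initial relaxations, a live edge can have violation above $2\eta$ only if its tail was raised in this pass. Such a tail is neither frozen nor in a closed core. Moreover, step 2 leaves violations of at most $2\eta$ inside $A$, so step 3 does not raise $A$. Consequently, right after a cluster's turn, every live edge with tail in that cluster has violation at most $2\eta$, whether or not the cluster was visited.

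*Convergence.* Let $L'=\max\{L,1\}$, and let $\Delta\le t/\lambda$ be the largest live error before a pass. From any vertex, follow tight live edges backward for $L'$ steps, stopping early at a vertex of zero error.

On unfrozen vertices, label plus live error is at most $Qt+t/\lambda\le\theta^+$. So a tight edge between unfrozen vertices has key at most $\theta^+$. Only the first vertex of the walk can be frozen. Its outgoing edge is handled by the initial relaxations, as is the entire walk when $L=0$. By Lemma 5.3, the pass propagates labels along the rest of the walk, losing at most $2\eta$ per edge.

After the pass, the live error is therefore at most $\gamma^{L'}\Delta+2\eta L'$. Since $L'\le1/\lambda$, we have $1-\gamma^{L'}\ge\lambda L'/2=\Omega(1/\log^4m)$. Hence $O(\log^5m)$ passes reduce the live error to $t/4+4\eta/\lambda\le t/2$.

*Running time.* The parameter $t$ at least halves between phases. A vertex raised in a phase has label at least $t/Q$, so within $O(\log m)$ further phases it is frozen or the algorithm has stopped. Each phase raises some vertex. We keep the violations in a heap, updated once per pass, and queue a vertex's clusters when it is first raised in the pass. All this work can be charged to raised vertices.

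A visit costs $\hat O(\operatorname{vol}A)$. So it remains to show that, for each $B$, a vertex $v\in B$ belongs to $A$ in only $O(\log m)$ phases. It lies in $B(\theta^+)\setminus B(\theta^-)$ in only that many, since its departure time must lie in $(\theta^-,\theta^+]$.

Now suppose $v$ lies in an open core during a phase with parameter $t$. Some core vertex $u$ has $d_u\ge\eta$. There is a path from $u$ to $v$ with at most $1/(2\lambda)$ edges, each with $|s_e|\le\theta^-$. After $O(\log m)$ further phases, live violations are at most this $\theta^-$. Together with (5), this shows that each edge $(a,b)$ of the path satisfies
$$\Big(1+\frac{2}{Q\lambda}\Big)d_b\ge\gamma d_a-2\theta^-.$$
Composing along the path gives $d_v\ge\eta/4-\theta^-/\lambda\ge\eta/8$. Thus $v$ is frozen within $O(\log m)$ more phases, unless the algorithm stops first. ∎

When $\lambda$ is very small, a negative cycle forces an almost uniform error on the vertices near it. It is then enough to search for a single number.

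Let $K$ be strongly connected, and let $x$ be a vertex of $K$. Let $\rho(v)$ be the least $\theta\ge0$ such that the edges with $|s_e|\le\theta$ strongly connect $v$ and $x$. This is computed by two bottleneck path searches. For $e=(u,v)$, put $\rho(e)=\max\{|s_e|,\rho(u),\rho(v)\}$.

**Lemma 6.3.** *Suppose $\lambda<m^{-7}$, and let $P=m^4$. In $\hat O(\operatorname{vol}K)$ time one can compute a number $\beta\ge0$, a safe $d$ and potentials $q$ with the following properties. For every edge $e=(u,v)$, writing $\mu_e=\rho(e)+\beta$,*
$$\lambda d_u\ge\beta-2m\lambda\mu_e,\tag{6}$$
*and the slack $\hat s_e$ after subtracting $d$ satisfies $\hat s_e+q_u-q_v\ge-\mu_e/P$.*

*Proof.* Let $P_0=4mP$. Call $b\ge0$ *low* if the lengths $s_e+\rho(e)/P_0+b$ have a negative cycle. By binary search with Lemma 3.1, find the largest value $r$ among the $\rho(e)$ for which $r/P_0$ is low.

- If there is no such value, set $\beta=0$ and $r=-1$.
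- If $r$ itself is low, set $\beta=r$.
- Otherwise bisect $[r/P_0,r]$ to find a low $\beta$ such that $\beta(1+1/P_0)$ is not low.

We claim that the lengths $s_e+\beta+(m+1)\mu_e/P_0$ have no negative cycle. Let $r'$ be the largest $\rho(e)$ on a simple cycle. If $r'>r$, then $r'/P_0$ is not low, and the claim follows because the cycle has at most $m$ edges. If $r'\le r$, then either $\beta=r$ makes every edge of the cycle nonnegative, or $\beta(1+1/P_0)$ is not low. Either way the claim holds.

Define
$$d_v=\max\{0,\ \beta/\lambda-2m(\beta+\rho(v))\}.$$
This gives (6). By (2), the claim, and $2m\lambda+(m+1)/P_0\le1/P$, the lengths $\hat s_e+\mu_e/P$ have no negative cycle. Lemma 3.1 supplies $q$.

It remains to prove that $d$ is safe when $\beta>0$. Since $\beta$ is low, (3) gives a vertex $u$ with $\lambda z_u\ge\beta+\rho(u)/P_0$. For any $v$, follow bottleneck paths from $u$ to $x$ and from $x$ to $v$. This gives
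$$z_v\ge(1-2m\lambda)z_u-m\rho(u)-m\rho(v)\ge\beta/\lambda-2m\beta-m\rho(v),$$
where the last step uses $(1-2m\lambda)/(\lambda P_0)\ge m$. Hence $z_v\ge d_v$. ∎

## 7 Almost linear time

Fix $y$, $p$ and a strongly connected subgraph $K$ with at least one edge.

**Splitting with a pivot.** For a pivot $x$, compute $y^x$ by Lemma 4.1. Apply Lemma 6.2 or Lemma 6.3 to its slacks, according to the size of $\lambda$, and put $\hat y=y^x-d$. In the first case define $q=0$ and $\mu_{(u,v)}=d_v$. In both cases, with $P$ as in the respective lemma,
$$r_e:=s_{\hat y}(e)+q_u-q_v\ge-\mu_e/P\qquad(e=(u,v)).\tag{7}$$

Give $e$ the key $\max\{\mu_e,\,Pr_e/m\}$. Give it length $1$ if it is a negative edge and $0$ if it is neutral. Run a sweep with the following rule, in which the inner and outer balls coincide. For an out-ball, choose the least integer radius at which the number of negative edges leaving the ball is at most $1/\log^2m$ times the number inside it. For an in-ball, count entering edges instead. Only edges available to the search are counted. The rule stops by radius $R=O(\log^3m)$.

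We *drop* the negative boundary edges so counted. No available neutral edge crosses the boundary in that direction, because neutral edges have length zero.

Halt the sweep at the largest $\theta>0$ for which $X(\theta)$ contains both ends of an edge whose scale $\mu_e$ and key both equal $\theta$. Call this edge the *witness*, and call $X(\theta)$ the *final piece*. If there is no such $\theta$, the final piece is empty. The *pieces* are the removed balls and the final piece.

**Lemma 7.1.** *Every simple cycle $C$ of $K$ with $s_{\hat y}(C)<0$ uses a dropped edge or lies within one piece.*

*Proof.* Let $\theta$ be the largest $\mu_e$ on $C$. Since $r(C)=s_{\hat y}(C)<0$, (7) shows that $\theta>0$ and that $r_e\le m\theta/P$ on $C$. Hence $C$ lies in $K_\theta$.

Suppose some ball born above $\theta$ meets $C$. The first such ball either contains $C$ or causes an edge of $C$ to be dropped. If no such ball meets $C$, then an edge of $C$ with $\mu_e=\theta$ would be a witness at $\theta$. So the sweep halts at $\theta$ or above, with $C$ in the final piece. ∎

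Every ball has volume at most $\frac34\operatorname{vol}K$. The purpose of the pivot is to make the final piece small too.

**Lemma 7.2.** *If $x$ is chosen with probability proportional to volume, then with probability at least $1/2$ the final piece has volume at most $\frac34\operatorname{vol}K$.*

*Proof.* Call $x$ *bad* if some execution with pivot $x$ has a larger final piece. Fix one such execution for each bad $x$, and call its final piece $X_x$. We claim that no two bad pivots $x,x'$, equal or not, satisfy both $x'\in X_x$ and $x\in X_{x'}$.

The claim implies the lemma. Let $\phi$ be the probability that a pivot is bad, and choose $x,x'$ independently. With probability at least $\phi(\phi-\frac14)$, both are bad and $x'\in X_x$. This event is disjoint from its mirror image, so $2\phi(\phi-\frac14)\le\phi^2$. Hence $\phi\le\frac12$.

Suppose the claim fails. Use primes for the execution with pivot $x'$, and assume that the halting thresholds satisfy $\theta'\le\theta$. Choose $w\in X_x\cap X_{x'}$, and let $e$ be the witness for $x$.

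By Lemma 5.2, there is a closed walk $C$ that goes from $x'$ to $w$, through $e$, and back to $x'$, using only edges of key at most $\theta$ in the execution for $x$. It has at most $4m$ edges and $O(\log^4m)$ hops, and each of its edges has $r\le m\theta/P$ and $\mu\le\theta$. Define $C'$ in the same way from the other execution, through $x$, $w$ and $e'$. Joining $C$ and $C'$ at $w$ gives a closed walk $Z$ through both pivots, with at most $8m$ edges and at most $H$ hops.

*Case 1: $\lambda\ge m^{-7}$.* Here $r=s_{\hat y}$. Let $b=4m^2\theta/(P\lambda)$. Applying property 2 of Lemma 4.1 for $x'$ to $C$ gives
$$(1-\gamma^{|C|})\big(y^{x'}_{x'}-\hat y_{x'}\big)\le4m^2\theta/P,$$
so $y^{x'}_{x'}\le\hat y_{x'}+b$.

Since $\hat y\le y$ and $\tilde f$ is $1$-Lipschitz, applying $\tilde f$ along any part of $C$ increases a nonnegative excess over $\hat y$ by at most $b$. Property 1 therefore gives
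$$\hat y'_w\le y^{x'}_w\le\hat y_w+2b.$$

By the same argument, propagating $y^x_x$ along $C'$ gives a label at $w$ of at most $\hat y'_w+2b\le\hat y_w+4b$. Continuing along $C$ to the head $v$ of $e$ gives $y^x_v\le\hat y_v+5b$. Thus
$$\theta=\mu_e=d_v\le5b=20\theta/m,$$
a contradiction.

*Case 2: $\lambda<m^{-7}$.* Let $s$ and $s'$ be the slacks of $y^x$ and $y^{x'}$. We first show that every $H$-hop closed walk $W$ at $x$ with at most $8m$ edges satisfies
$$s(W)\ge\tfrac12\max_{g\in W}|s_g|.\tag{8}$$

Propagate $y^x_x$ along $W$ using $\tilde f$. By property 1, the excess of the label over $y^x$ stays nonnegative. Since also $y^x\le y$, an edge $g$ increases this excess by at most $s_g$. So every prefix of $W$ has nonnegative total slack. Let $\sigma_W=\max_W|s|$. The prefix just before or just after a maximizing edge then has slack at least $\sigma_W$.

By property 2, the discounted sum of slacks on the complementary suffix is nonnegative. Its ordinary sum is therefore at least $-(8m)^2\lambda\sigma_W\ge-\sigma_W/2$. This proves (8), and the same holds for $x'$ and $s'$.

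Put $a=5m^2\theta/P$. By (2), (6) and the bounds on $r$ and $\mu$ along the two walks,
$$s(C)+|C|\beta\le a,\qquad s'(C')\le a.\tag{9}$$
Let $\delta=y^{x'}-y^x$. Let $\sigma$, $\sigma'$ and $U$ be the maxima on $Z$ of $|s|$, $|s'|$ and $|\lambda\delta|$. Each edge $g=(u,v)$ has $s'_g-s_g=\gamma\delta_u-\delta_v$. Hence any two values of $\lambda\delta$ on $Z$ differ by at most
$$\xi:=8m\lambda(\sigma+\sigma'+U).$$

The walk $C$ passes through $x'$, and $C'$ passes through $x$. So (2), (8) and (9) give
$$0\le s'(C)\le a-|C|\beta-\lambda\sum_{C}\delta,\qquad 0\le s(C')\le a+\lambda\sum_{C'}\delta.$$
Thus some value of $\lambda\delta$ on $Z$ is at most $a-\beta$, and some value is at least $-a$. It follows that $U\le a+\xi$ and $\beta\le2a+\xi$.

By (2) and (9), both $s(Z)$ and $s'(Z)$ are at most $2a+4mU$. Applying (8) to $Z$ gives $\sigma+\sigma'=O(m)(a+\xi)$. Substituting into the definition of $\xi$ gives $\xi=O(m^2\lambda)(a+\xi)$, so $\xi\le a$.

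Finally, $Z$ contains both $x$ and $e$, so $\rho(e)\le\sigma$. Therefore
$$\theta=\rho(e)+\beta=O(ma)=O(\theta/m),$$
again a contradiction. ∎

**Lemma 7.3.** *Given an upper bound and potentials with $k$ negative edges, one can compute an upper bound and potentials with at most $k/2$ negative edges in $\hat O(m)$ expected time.*

*Proof.* Split each strongly connected component of $G$ that has an edge. Try random pivots until the final piece has at most three quarters of the component's volume. By Lemma 7.2, the expected number of attempts is at most two. Replace $y$ by $\hat y$ on the component, and recurse on the subgraphs induced by the pieces.

The pieces are disjoint, and the recursion has depth $O(\log m)$. So the expected time is $\hat O(m)$. Each level drops at most $k/\log^2m$ edges, so at most $k/2$ are dropped in total.

By Lemma 7.1, induction and (2), every cycle with negative slack under the final $y$ uses a dropped edge. The slack of a cycle equals its length under $c_e-\lambda y_u$. Lemma 3.1, applied to these lengths without the dropped edges, gives potentials that neutralize all the other edges. ∎

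**Proof of Theorem 1.1.** Start with the upper bound $y_v=\max_ec_e/\lambda$ and with $p=0$. After $O(\log m)$ applications of Lemma 7.3, every edge is neutral. Run Dijkstra's algorithm with initial labels $y$ and maps $f_e$. The result is an upper bound with no negative slack, so it equals $y^*$.

We check the output against (1) in $O(m)$ time. If the check fails, or if the run exceeds a sufficiently large constant times its expected time bound, we start again. Each attempt succeeds with constant probability. So the algorithm is always correct and takes $m^{1+o(1)}$ expected time. ∎

**Remark 7.4.** The theorem concerns a single discount factor. The proof does not extend as written to edge-dependent discounts or to general two-variable inequalities. In particular, Lemma 4.2 needs the slopes to be ranked by polynomially bounded integers. The only superpolylogarithmic overheads come from Lemmas 3.1 and 4.2.

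## References

- [AV06] D. Andersson, S. Vorobyov. Fast algorithms for monotonic discounted linear programs with two variables per inequality. Isaac Newton Institute preprint, 2006.
- [BGW20] A. Bernstein, M. Probst Gutenberg, C. Wulff-Nilsen. Near-optimal decremental SSSP in dense weighted digraphs. FOCS 2020.
- [BNW22] A. Bernstein, D. Nanongkai, C. Wulff-Nilsen. Negative-weight single-source shortest paths in near-linear time. FOCS 2022.
- [CM94] E. Cohen, N. Megiddo. Improved algorithms for linear inequalities with two variables per inequality. SIAM J. Comput., 1994.
- [Fin24] J. T. Fineman. Single-source shortest paths with negative real weights in $\tilde O(mn^{8/9})$ time. STOC 2024.
- [HJQ25a] Y. Huang, P. Jin, K. Quanrud. Faster single-source shortest paths with negative real weights via proper hop distance. SODA 2025.
- [HJQ25b] Y. Huang, P. Jin, K. Quanrud. Faster negative length shortest paths by bootstrapping hop reducers. arXiv:2506.00428.
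- [HJS25] B. Haeupler, Y. Jiang, T. Saranurak. Deterministic negative-weight shortest paths in nearly linear time via path covers. Preprint, 2025.
- [HLLZ26] I. M. Hair, G. Z. Li, J. Li, J. Zhang. Bellman-Ford in almost-linear time. arXiv:2607.19346.
- [HN94] D. S. Hochbaum, J. Naor. Simple and fast algorithms for linear and integer programs with two variables per inequality. SIAM J. Comput., 1994.
- [JKLS25] S. Jiang, M. Kapralov, L. Li, A. Sidford. Generalized flow in nearly-linear time on moderately dense graphs. arXiv:2510.17740.
- [Kar22] A. Karczmarz. Improved strongly polynomial algorithms for deterministic MDPs, 2VPI feasibility, and discounted all-pairs shortest paths. SODA 2022.
- [KO81] R. M. Karp, J. B. Orlin. Parametric shortest path algorithms with an application to cyclic staffing. Discrete Appl. Math., 1981.
- [KS26] S. Khanna, J. Song. An $n^{2+o(1)}$ time algorithm for single-source negative weight shortest paths. arXiv:2602.16638.
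- [Li25] J. Li. Deterministic padded decompositions and negative-weight shortest paths. Preprint, 2025.
- [LLZ26] G. Z. Li, J. Li, J. Zhang. Bellman-Ford in almost-linear time for dense graphs. arXiv:2602.16153.
- [Meg83] N. Megiddo. Applying parallel computation algorithms in the design of serial algorithms. J. ACM, 1983.
- [MTZ10] O. Madani, M. Thorup, U. Zwick. Discounted deterministic Markov decision processes and discounted all-pairs shortest paths. ACM Trans. Algorithms, 2010.
- [OvL81] M. H. Overmars, J. van Leeuwen. Maintenance of configurations in the plane. J. Comput. Syst. Sci., 1981.
- [PT87] C. H. Papadimitriou, J. N. Tsitsiklis. The complexity of Markov decision processes. Math. Oper. Res., 1987.
- [PY15] I. Post, Y. Ye. The simplex method is strongly polynomial for deterministic Markov decision processes. Math. Oper. Res., 2015.
- [Sey95] P. D. Seymour. Packing directed circuits fractionally. Combinatorica, 1995.
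- [Tar83] R. E. Tarjan. An improved algorithm for hierarchical clustering using strong components. Inform. Process. Lett., 1983.
- [YTO91] N. E. Young, R. E. Tarjan, J. B. Orlin. Faster parametric shortest path and minimum-balance algorithms. Networks, 1991.
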